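\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Mat}{\operatorname{Mat}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\St}{\operatorname{St}}
\newcommand{\bsep}{\beta_{\rm sep}}

\title{Linearization of orbit problems and degree bounds for separating invariants in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

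\begin{document}

\begin{abstract}
We reduce the orbit problems of an arbitrary connected reductive group $G$ to simultaneous conjugation of matrices, in every characteristic. For a representation $V$ we construct an equivariant map of degree one from $V$ to tuples of matrices of size $D^{O(\dim G)}$, where $D$ is polynomial in $\dim V$, the size of the weights and the Coxeter number. The map preserves and reflects equality of orbits, containment of orbit closures and intersection of orbit closures.

It follows that invariants of degree $D^{O(\dim G)}$ separate closed orbits, and that they generate the invariant ring up to a bounded power of Frobenius. In every positive characteristic, the size of the matrices and the separating degree are optimal up to the constant in the exponent. For pairs of cubic forms in $n$ variables in characteristic $2$, the degree needed to separate closed orbits, or to define the null cone, is $2^{n^{2+o(1)}}$.
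\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Motivation}

Throughout, $K$ is an algebraically closed field of characteristic $p\geq 0$. Our main interest is in $p>0$. This paper concerns two questions about actions of reductive groups. How large must the degree of an invariant be to tell two closed orbits apart? And can questions about orbits be turned into linear algebra? Here is a special case of our answer to the first question.

\begin{theorem}\label{thm:cubic}
Let $\SL_n$ act on pairs of cubic forms in $n\geq 5$ variables. In every characteristic, any two distinct closed orbits are separated by an invariant of degree at most $2^{O(n^2\log n)}$. If $p=2$, there is a pair of cubic forms outside the null cone at which all homogeneous invariants of positive degree less than $2^{\lfloor (n-2)/3\rfloor^2}$ vanish.
\end{theorem}

In characteristic zero, general degree bounds are due to Popov \cite{Popov} and Derksen \cite{Derksen}, and Derksen and Makam \cite{DM-exp} showed that exponential growth does occur. There is also an analytic approach to orbit problems through norm minimization \cite{BFGOWW}. In positive characteristic, norms are not available, and neither is the Reynolds operator on which the upper bounds rely. Derksen and Makam \cite{DM-poly} stressed that this makes degree bounds all the more important for algorithmic invariant theory and for the program of \cite{GCTV}. They proved lower bounds of the form $2^{\Omega(n)}$ for quintuples of $n\times n\times n$ tensors in every characteristic, and for triples of cubic forms when $p\neq 2$.

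Much less is known about upper bounds when $p>0$. Kemper \cite{Kemper} gave an algorithm that computes the invariant ring. There are degree bounds for finite groups and tori \cite{DK}, for quivers \cite{DM-quiver,DM-oc}, and for representations defined over $\Z$ when $p$ is large \cite{DM-weyl}. We know of no published bound for separating invariants that covers all reductive groups in all characteristics.

One action is well understood in every characteristic, namely simultaneous conjugation of matrices. Its orbits are isomorphism classes of modules, and its invariants come from characteristic polynomials. We show that every action of a connected reductive group embeds in this one with no loss of information about orbits, and we determine how large the matrices need to be.

\section{Introduction and main results}

We first fix notation. We then state the linearization theorem, the upper and lower degree bounds, and a consequence for closed orbits.

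\subsection{Invariant theory}
Let $G$ be a nontrivial connected reductive group and let $V$ be a rational representation of dimension $N\geq 1$. We write $O_v$ for the orbit of $v$. The closures $\overline{O_v}$ and $\overline{O_w}$ meet if and only if $f(v)=f(w)$ for all $f\in K[V]^G$ \cite{MFK,Haboush}. The null cone is the set of $v$ with $0\in\overline{O_v}$. As in \cite{DM-poly}, we consider the numbers
\[
\sigma(G,V)\leq \bsep(G,V)\leq \beta(G,V).
\]
They are the least degrees up to which homogeneous invariants of positive degree respectively define the null cone, separate disjoint orbit closures, and generate $K[V]^G$.

Passing to a finite central cover changes neither orbits nor invariants. So we assume that $G=(K^*)^s\times G'$ with $G'$ semisimple and simply connected. Fix a maximal torus and a set of positive roots. For a weight $\mu$, let $|\mu|$ be the largest absolute value among the pairings $\langle\mu,\alpha^\vee\rangle$ with all coroots and the $s$ coordinates of $\mu$ on $(K^*)^s$. This is a norm invariant under the Weyl group. For a finite dimensional $G$-module $M$, let $|M|$ be the largest norm of a weight of $M$.

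Let $\rho$ be half the sum of the positive roots and put $h=|\rho|+1$. This is the largest Coxeter number of a simple factor, or $1$ if $G$ is a torus. Fix an integer $d\geq 1$ with $|V|\leq d$, and set
\[
D=6(Nd+h).
\]
For $\SL_n$ acting on forms of degree $d$ we have $|V|=d$ and $h=n$.

\subsection{Linearization}
For a tuple $X\in\End(E)^k$, we write $O_X$ for its orbit under simultaneous conjugation by $\GL(E)$.

\begin{theorem}\label{thm:main}
In every characteristic, there are a $G$-module $E$ of dimension $m\leq D^{\frac32\dim G}$ and a $G$-equivariant polynomial map of degree at most one
\[
A=(A_1,\dots,A_k):V\longrightarrow \End(E)^k,\qquad k\leq (N+1)m^2,
\]
such that for all $v,w\in V$:
\begin{enumerate}
\item $O_v=O_w$ if and only if $O_{A(v)}=O_{A(w)}$;
\item $w\in\overline{O_v}$ if and only if $A(w)\in\overline{O_{A(v)}}$;
\item $\overline{O_v}\cap\overline{O_w}\neq\emptyset$ if and only if $\overline{O_{A(v)}}\cap\overline{O_{A(w)}}\neq\emptyset$.
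\end{enumerate}
\end{theorem}

The module $E$ is explicit and depends only on $G$ and $D$. The $A_i$ are a basis of all equivariant maps $V\to\End(E)$ of degree at most one, so they are found by solving linear equations. For fixed $G$, the size $m$ is polynomial in $N$ and $d$. For matrix tuples, the right-hand sides of (1) and (3) can be decided in polynomial time \cite{BL,FS,DM-oc}.

The proof has two halves. For (3), we show that every invariant, whatever its degree, is an eigenvalue of a noncommutative polynomial in the $A_i$. For (2), we show that every non-containment of orbit closures is witnessed by the rank of a block matrix in the $A_i$. Such matrices are relatives of the flattenings of \cite{LO}.

Several ingredients have earlier sources. Steinberg modules were first used in place of the Reynolds operator by Haboush \cite{Haboush}. Algebras of covariants on a bounded set of weights were studied by \v{S}penko and Van den Bergh \cite{SVdB} in their work on noncommutative resolutions. The ideals in Section~\ref{sec:roots}, and the degree estimate for their generators, come from Blickle, Musta\c{t}\u{a} and Smith \cite{BMS}. We use them to obtain an analogue of the Steinitz rearrangement lemma (see \cite{GS}). The pigeonhole step in Section~\ref{sec:closures} is the one behind Skoda's theorem for test ideals \cite{HT}.

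\subsection{Degree upper bounds}

\begin{theorem}\label{thm:upper}
In every characteristic,
\[
\bsep(G,V)\leq D^{5\dim G}.
\]
If $p>0$, there is moreover a power $p^e\leq D^{\dim G}$ such that, for every $f\in K[V]^G$, the power $f^{p^e}$ is a polynomial in invariants of degree at most $D^{10\dim G}$. If $p\geq D$ one can take $p^e=1$, so that $\beta(G,V)\leq D^{10\dim G}$.
\end{theorem}

These bounds do not depend on $p$. For a fixed number of cubic forms or of $n\times n\times n$ tensors they are $2^{O(n^2\log n)}$. The direct route would be to take a separating polynomial from the effective Nullstellensatz and make it invariant by Haboush's construction. That raises an already exponential degree to a power of order $\dim G$, so the exponent becomes quadratic in $\dim G$. Avoiding this loss is what makes our bound sharp.

\subsection{Degree lower bounds}
Let $p>0$, let $q\geq p$ be a power of $p$, and let $W=K^n$. Let $\mathcal Q_q\subseteq\Sym^{q+1}(W)$ be the span of the products $b^qb'$ with $b,b'\in W$. This is a subrepresentation of dimension $n^2$. Its elements are the $q$-bic forms of \cite{Cheng}.

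\begin{theorem}\label{thm:lower}
Let $n\geq5$, and let $V$ be $\Sym^{q+1}(W)^{\oplus2}$ or $\mathcal Q_q^{\oplus2}$. Then
\[
\sigma(\SL_n,V)\geq q^{\lfloor (n-2)/3\rfloor^2}.
\]
\end{theorem}

The lower bounds of \cite{DM-exp,DM-poly} are lifted from a torus in a stabilizer. We use a finite group of unipotent symmetries of order $q^{\Omega(n^2)}$ instead. Unipotent subgroups were used earlier by Elmer and Kohls \cite{EK} to show that $\sigma(G,V)$ is unbounded as $V$ varies.

\begin{corollary}\label{cor:optimal}
Let $q\geq n\geq5$, $G=\SL_n$, $V=\mathcal Q_q^{\oplus2}$ and $d=q+1$. Then $\bsep(G,V)\geq D^{(\dim G)/245}$. Any map of degree at most one from $V$ to tuples of $m\times m$ matrices that has property (3) of Theorem~\ref{thm:main} satisfies $2m^3\geq D^{(\dim G)/245}$.
\end{corollary}

So in every positive characteristic, the bounds on $m$ and on $\bsep$ are optimal up to the constant in the exponent. This does not determine the growth for each particular family. For tensors, and for cubic forms in odd characteristic, we do not improve the lower bounds of \cite{DM-poly}. We also give no bound on $\beta(G,V)$ when $0<p<D$.

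\subsection{Closed orbits}
The polystability tests of \cite{DM-poly} must decide whether a given point of $\overline{O_v}$ lies in $O_v$. In characteristic zero this is a computation with Lie algebras. In positive characteristic stabilizers need not be smooth, and \cite{DM-poly} resorts to Gr\"obner bases. Theorem~\ref{thm:main} restores a linear test. Let $C_v\subseteq\End(E)$ be the space of matrices that commute with all $A_i(v)$.

\begin{corollary}\label{cor:closed}
A point $w\in\overline{O_v}$ lies in $O_v$ if and only if $\dim C_w=\dim C_v$. If $E$ is a semisimple module over the unital algebra generated by the $A_i(v)$, then $O_v$ is closed.
\end{corollary}

\subsection{Organization}
Section~\ref{sec:small} constructs $E$ and $A$. Section~\ref{sec:roots} expresses invariants through $A$, and Section~\ref{sec:closures} describes orbit closures by rank conditions. In Section~\ref{sec:upper} we prove Theorems~\ref{thm:main} and~\ref{thm:upper} and Corollary~\ref{cor:closed}. Section~\ref{sec:lower} contains the proofs of Theorem~\ref{thm:lower}, Corollary~\ref{cor:optimal} and Theorem~\ref{thm:cubic}.

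\section{Representations with small weights}\label{sec:small}

In Sections~\ref{sec:small}--\ref{sec:closures} we assume $p>0$. Let $r$ be the rank of $G$ and $\nu$ the number of positive roots, so $\dim G=r+2\nu$. Put $S=K[V]$, and let $S_{\leq j}$ be the space of polynomials of degree at most $j$.

\subsection{Facts from representation theory}
For a dominant weight $\mu$, let $L(\mu)$, $\nabla(\mu)$ and $\Delta(\mu)$ be the simple, induced and Weyl modules of highest weight $\mu$. For $q=p^j$, let $G_q$ be the $j$-th Frobenius kernel of $G$ and let $\St_q=L((q-1)\rho)$ be the Steinberg module. We use the following facts from \cite{Jantzen}.
\begin{enumerate}
\item[(F1)] $\Ext^1_G(\Delta(\lambda),\nabla(\mu))=0$ for all dominant $\lambda,\mu$ (II.4.13).
\item[(F2)] If $\lambda$ is dominant and $\lambda+\mu$ is dominant for every weight $\mu$ of a finite dimensional module $X$, then $\nabla(\lambda)\otimes X$ is filtered by induced modules. This follows from the tensor identity (I.3.6) and Kempf's vanishing theorem (II.4.5).
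\item[(F3)] If $\mu$ is dominant and $\langle\mu+\rho,\alpha^\vee\rangle\leq p$ for all positive roots $\alpha$, then $L(\mu)=\nabla(\mu)=\Delta(\mu)$ (II.5.6).
\item[(F4)] $\St_q=\nabla((q-1)\rho)=\Delta((q-1)\rho)$ has dimension $q^\nu$ (II.3.18--19), and it is projective as a $G_q$-module (II.10.2).
\item[(F5)] $G_q$ acts trivially on a $G$-module if and only if all matrix coefficients of the module are $q$-th powers in $K[G]$ (I.9.5).
\end{enumerate}
We also use that $|M^*|=|M|$, that $|M\otimes M'|\leq|M|+|M'|$, and that $|L(\mu)|=|\mu|$.

\begin{definition}
Put $R=D/3=2Nd+2h$. A finite dimensional $G$-module $M$ is \emph{small} if $|M|\leq R$.
\end{definition}

This restricts the weights of $M$, but not their multiplicities.

\begin{lemma}\label{lem:split}
There is a $G$-module $\Sigma$, whose dimension is a power of $p$ and at most $D^{2\nu}$, such that every short exact sequence of small modules splits after tensoring with $\Sigma$. If $p\geq D$, one can take $\Sigma=K$.
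\end{lemma}

\begin{proof}
Let $0\to M'\to M\to M''\to0$ be such a sequence and put $X=M'\otimes (M'')^*$. Then $|X|\leq2R$ and
\[
\Ext^1_G(\Sigma\otimes M'',\Sigma\otimes M')=\Ext^1_G(\Sigma,\Sigma\otimes X).
\]
It suffices to choose $\Sigma$ so that this group vanishes whenever $|X|\leq 2R$.

If $p\geq D$, take $\Sigma=K=\Delta(0)$. A composition factor $L(\mu)$ of $X$ satisfies $\langle\mu+\rho,\alpha^\vee\rangle\leq2R+h-1\leq p$. So it is an induced module by (F3), and (F1) gives the vanishing.

If $p<D$, let $q$ be the smallest power of $p$ that exceeds $2R$. Then $q\leq2Rp\leq D^2$. Take $\Sigma=\St_q$. For every weight $\mu$ of $X$, the weight $(q-1)\rho+\mu$ is dominant. So $\Sigma\otimes X$ is filtered by induced modules, by (F2). Since $\Sigma$ is a Weyl module, (F1) applies again.
\end{proof}

\subsection{The matrices}
Define
\[
E=\bigoplus_{\mu\ \mathrm{dominant},\ |\mu|\leq R}\Sigma\otimes L(\mu),\qquad m=\dim E .
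\]
A weight is determined by its $s$ central coordinates and its pairings with the simple coroots. So there are at most $(2R+1)^r$ summands. Weyl's formula gives $\dim L(\mu)\leq\dim\nabla(\mu)\leq(R+1)^\nu$. Hence
\[
m\leq D^{3\nu+r}\leq D^{\frac32\dim G}.
\]

\begin{definition}
A \emph{linear covariant} from $M$ to $M'$ is a polynomial map $\Phi:V\to\Hom(M,M')$ of degree at most one with $\Phi(gu)=g\Phi(u)g^{-1}$ for all $g\in G$ and $u\in V$. Equivalently, it is a $G$-homomorphism $M\to M'\otimes S_{\leq1}$.
\end{definition}

Let $A_1,\dots,A_k$ be a basis of the linear covariants from $E$ to $E$. Clearly $k\leq(N+1)m^2$.

\begin{lemma}\label{lem:block}
If $M$ is small, then $\Sigma\otimes M$ is a direct summand of $E^{\oplus a}$ for some $a$. Let $M$ and $M'$ be small, and fix such decompositions for both. Then every linear covariant from $\Sigma\otimes M$ to $\Sigma\otimes M'$, extended by zero, is a block matrix whose blocks are linear combinations of $A_1,\dots,A_k$.
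\end{lemma}

\begin{proof}
By Lemma~\ref{lem:split} and induction on the length, $\Sigma\otimes M$ is the direct sum of the modules $\Sigma\otimes L(\mu)$, where $L(\mu)$ runs over the composition factors of $M$. Each of these is a summand of $E$. The blocks of a linear covariant from $E^{\oplus a}$ to $E^{\oplus a'}$ are linear covariants from $E$ to $E$.
\end{proof}

\section{Invariants via Frobenius roots}\label{sec:roots}

For a torus, the Steinitz lemma says that an invariant monomial can be built one variable at a time while the weights of the partial products stay bounded. The next proposition does the same for an arbitrary invariant of $G$.

\begin{proposition}\label{prop:chain}
Let $0\neq f\in K[V]^G$ be homogeneous of degree $\delta\geq1$, and let $q\geq\delta$ be a power of $p$. There are finite dimensional $G$-submodules $M_0,\dots,M_q$ of $S$ with
\[
M_0=K,\qquad M_q=Kf,\qquad M_{a+1}\subseteq M_a\cdot S_{\leq1},\qquad |M_a|\leq(2N-1)d .
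\]
\end{proposition}

\begin{proof}
Choose a basis $x_1,\dots,x_N$ of $V^*$ consisting of weight vectors. The monomials $x^\gamma$ with $0\leq\gamma_i<q$ form a basis of $S$ over its subring of $q$-th powers. For $0\leq a\leq q$ write
\[
f^a=\sum_\gamma g_{a,\gamma}^{\,q}\,x^\gamma ,
\]
and let $I_a$ be the ideal generated by the $g_{a,\gamma}$.

For an ideal $J$, let $J^{[q]}$ be the ideal generated by the $q$-th powers of its elements. Suppose that $f^a=\sum_j b_jy_j^q$ with $y_j\in J$. Expanding the $b_j$ in the basis $x^\gamma$ shows that every $g_{a,\gamma}$ lies in $J$. So $I_a$ is the smallest ideal $J$ with $f^a\in J^{[q]}$. This description does not involve coordinates and $f$ is invariant, so $I_a$ is $G$-stable. It also gives
\[
S=I_0\supseteq I_1\supseteq\dots\supseteq I_q=(f).
\]

Every monomial of $f^a$ has degree $a\delta$ and weight $0$. Hence a nonzero $g_{a,\gamma}$ is homogeneous of degree $(a\delta-\sum_i\gamma_i)/q$, and it is a weight vector of weight $-\mathrm{wt}(x^\gamma)/q$. This weight has norm at most $Nd$. With $c_a=\lfloor a\delta/q\rfloor$, the degree lies between $c_a-N+1$ and $c_a$.

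Let $M_a$ be the homogeneous component of $I_a$ of degree $c_a$. It is a $G$-module. It is spanned by products of the $g_{a,\gamma}$ with monomials of degree at most $N-1$, so $|M_a|\leq(2N-1)d$. Clearly $M_0=K$ and $M_q=Kf$. Finally, $I_a$ is generated in degrees at most $c_a$, and $c_{a+1}-c_a\in\{0,1\}$ because $\delta\leq q$. Therefore
\[
M_{a+1}\subseteq(I_a)_{c_{a+1}}\subseteq M_a\cdot S_{\leq1}.\qedhere
\]
\end{proof}

Let $\pi\in\End(E)$ be the projection onto the summand $\Sigma\otimes L(0)=\Sigma$.

\begin{proposition}\label{prop:word}
For every $f\in K[V]^G$ there is a polynomial $P$ in $k$ noncommuting variables such that
\[
P(A_1(u),\dots,A_k(u))=f(u)\,\pi\qquad\text{for all }u\in V .
\]
Consequently $f^{\dim\Sigma}=F\circ A$ for some $\GL(E)$-invariant polynomial $F$ on $\End(E)^k$.
\end{proposition}

\begin{proof}
The constant map $\pi$ is a linear covariant. So for the first statement we may assume that $f$ is nonzero and homogeneous of positive degree. Take $M_0,\dots,M_q$ from Proposition~\ref{prop:chain}.

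The module $M_a\otimes S_{\leq1}$ is small. By Lemma~\ref{lem:split}, the multiplication map
\[
\Sigma\otimes M_a\otimes S_{\leq1}\longrightarrow\Sigma\otimes(M_a\cdot S_{\leq1})
\]
has a $G$-equivariant section. Its restriction to $\Sigma\otimes M_{a+1}$ is a linear covariant $\Phi_a$ from $\Sigma\otimes M_{a+1}$ to $\Sigma\otimes M_a$. Let $\varepsilon_u:\Sigma\otimes S\to\Sigma$ be evaluation at $u$. Since $\Phi_a$ comes from a section of multiplication, we have $\varepsilon_u\circ\Phi_a(u)=\varepsilon_u$ on $\Sigma\otimes M_{a+1}$. Hence
\[
\Phi_0(u)\Phi_1(u)\cdots\Phi_{q-1}(u)\,(y\otimes f)=f(u)\,y\otimes1\qquad\text{for all }y\in\Sigma .
\]
Identify both $\Sigma\otimes M_0$ and $\Sigma\otimes M_q$ with the image of $\pi$, and apply Lemma~\ref{lem:block} to each $\Phi_a$. Then $f(u)\pi$ is a product of block matrices whose blocks are linear in the $A_i(u)$. Multiplying out gives $P$.

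Since $\dim\Sigma$ is a power of $p$,
\[
\det\bigl(1-tP(A(u))\bigr)=(1-tf(u))^{\dim\Sigma}=1-t^{\dim\Sigma}f(u)^{\dim\Sigma}.
\]
So we can take $F(X)$ to be minus the coefficient of $t^{\dim\Sigma}$ in $\det(1-tP(X))$.
\end{proof}

\section{Orbit closures via Frobenius kernels}\label{sec:closures}

The equations of an orbit closure may have large degree, and then they may also have large weights. We use Frobenius to divide these weights by $q$.

Let $M$ be a finite dimensional $G$-module on which $G_q$ acts trivially. Let $M^{1/q}$ be the same abelian group with the same action of $G$, but with $c\in K$ acting as $c^q$ did before. The matrix coefficients of $M^{1/q}$ are the $q$-th roots of those of $M$. By (F5), $M^{1/q}$ is again a rational $G$-module. Its weights are those of $M$ divided by $q$.

Put $Q=\End(\St_q)$. For any finite dimensional $G$-module $M$, define
\[
\mathcal C(M)=\bigl((Q\otimes M)^{G_q}\bigr)^{1/q}.
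\]
This is a $G$-module because $G_q$ is normal in $G$. Since $|Q|\leq2(q-1)(h-1)$, we have
\begin{equation}\label{eq:contract}
|\mathcal C(M)|\leq2h+|M|/q .
\end{equation}
By (F4), $Q^*$ is projective over $G_q$. So $(Q\otimes-)^{G_q}=\Hom_{G_q}(Q^*,-)$ is an exact functor on $G_q$-modules.

\begin{proposition}\label{prop:rank}
Let $Y\subseteq V$ be closed, nonempty and $G$-stable, and let $w\in V\setminus Y$. There is a linear covariant $\Phi$ between small modules such that $\Phi(w)$ is surjective and $\Phi(v)$ is not surjective for any $v\in Y$.
\end{proposition}

\begin{proof}
Let $B_j\subseteq K[Y]$ be the image of $S_{\leq j}$. It is a $G$-module with $|B_j|\leq jd$. Let $\ell_1,\dots,\ell_N$ be a basis of the space of polynomials in $S_{\leq1}$ that vanish at $w$.

Some polynomial vanishes on $Y$ and takes the value $1$ at $w$. So in $K[Y]$ the constant $1$ equals a polynomial in the $\ell_i$ without constant term, say of degree at most $c$. Thus on $Y$, a monomial of degree $j$ in the $\ell_i$ is a linear combination of monomials of degrees $j+1,\dots,j+c$.

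Choose a power $q\geq\max(c,p)$ of $p$. Applying the last remark repeatedly, we see that $B_{(N+1)q}$ is spanned by monomials in the $\ell_i$ of degree greater than $Nq$ and at most $(N+1)q$. Each such monomial is divisible by some $\ell_i^q$. Hence the map
\begin{equation}\label{eq:onto}
B_{Nq}^{\oplus N}\longrightarrow B_{(N+1)q},\qquad(b_1,\dots,b_N)\longmapsto\sum_i\ell_i^qb_i
\end{equation}
is surjective. By (F5), $\ell^q$ is $G_q$-invariant for every $\ell\in S_{\leq1}$. So \eqref{eq:onto} is a homomorphism of $G_q$-modules.

Put $M=\mathcal C(B_{Nq})$ and $M'=\mathcal C(B_{(N+1)q})$. By \eqref{eq:contract}, both $V^*\otimes M$ and $M'$ have weights of norm at most $2h+(N+1)d\leq R$. So they are small. The map
\[
S_{\leq1}\times M\longrightarrow M',\qquad(\ell,y)\longmapsto\ell^qy
\]
is $G$-equivariant. It is bilinear, because scalars act on $M$ and $M'$ through their $q$-th powers. Therefore
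\[
\Phi(u):V^*\otimes M\longrightarrow M',\qquad\ell\otimes y\longmapsto(\ell-\ell(u))^q\,y
\]
defines a linear covariant.

The image of $\Phi(w)$ is $\sum_i\ell_i^qM$. Applying the exact functor $(Q\otimes-)^{G_q}$ to \eqref{eq:onto} shows that this is all of $M'$.

Now let $v\in Y$. Evaluation at $v$ is an additive map $Q\otimes B_{(N+1)q}\to Q$, and it kills the image of $\Phi(v)$. It does not kill the $G$-invariant element $\mathrm{id}\otimes1\in M'$. So $\Phi(v)$ is not surjective.
\end{proof}

\section{Linearization and degree upper bounds}\label{sec:upper}

\subsection{Linearization}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
First let $p>0$, and take $E$ and $A$ from Section~\ref{sec:small}. Since $A$ is an equivariant morphism, it maps $O_v$ into $O_{A(v)}$ and $\overline{O_v}$ into $\overline{O_{A(v)}}$. This proves the three forward implications.

For the converse in (2), suppose that $w\notin\overline{O_v}$. Take $\Phi$ from Proposition~\ref{prop:rank} with $Y=\overline{O_v}$. By Lemma~\ref{lem:block}, there is a block matrix $P(X)$, whose blocks are linear combinations of $X_1,\dots,X_k$, such that $P(A(u))$ is the extension by zero of $\mathrm{id}_\Sigma\otimes\Phi(u)$. Then
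\[
\operatorname{rank}P(A(w))>\operatorname{rank}P(A(v)).
\]
The rank of $P(X)$ is invariant under conjugation of $X$ and is lower semicontinuous. Hence $A(w)\notin\overline{O_{A(v)}}$.

If $O_{A(v)}=O_{A(w)}$, then (2) gives $\overline{O_v}=\overline{O_w}$. An orbit is open in its closure, so $O_v=O_w$. This proves (1).

For (3), suppose that $\overline{O_{A(v)}}$ meets $\overline{O_{A(w)}}$, and let $f\in K[V]^G$. Proposition~\ref{prop:word} gives $f(v)^{\dim\Sigma}=f(w)^{\dim\Sigma}$. Since $\dim\Sigma$ is a power of $p$, we get $f(v)=f(w)$. So $\overline{O_v}$ meets $\overline{O_w}$.

Now let $p=0$. Define $E$ and $A$ in the same way, with $\Sigma=K$. The modules $V$ and $E$ come by base change from direct sums of Weyl modules for the split form of $G$ over $\Z$. Linear covariants are the solutions of a finite system of linear equations with integer coefficients. So we can choose the basis $A_1,\dots,A_k$ to be integral, and it then reduces to a basis of the linear covariants modulo all but finitely many primes. The choice of basis has no effect on (1)--(3). By (F3), the reduction of $E$ modulo a prime at least $D$ is the module of Section~\ref{sec:small}. Hence (1)--(3) hold for the reduction of $A$ over algebraically closed fields of all sufficiently large characteristics.

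By B\'ezout's inequality, the orbit closures involved are cut out by polynomials whose degree is bounded independently of the point and of the field \cite{Heintz}. A point lies in such a closure exactly when all polynomials of that bounded degree vanishing on the orbit vanish at the point. So (1)--(3) are first order statements in the language of fields. As they hold in all large characteristics, they hold in characteristic zero.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:closed}]
The stabilizer of $A(u)$ in $\GL(E)$ is the group of units of the algebra $C_u$. So $\dim O_{A(u)}=m^2-\dim C_u$. If $w\in\overline{O_v}$, then $A(w)\in\overline{O_{A(v)}}$. The two matrix orbits then coincide exactly when their dimensions agree, and Theorem~\ref{thm:main}(1) gives the first statement.

If $E$ is semisimple, then $O_{A(v)}$ is closed \cite{Artin}. So every $w\in\overline{O_v}$ has $A(w)\in O_{A(v)}$, and hence $w\in O_v$.
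\end{proof}

\subsection{Degree bounds}
We use two results on the invariants of $k$-tuples of $m\times m$ matrices, valid in every characteristic. They are generated by the coefficients of the characteristic polynomials of words in the matrices \cite{Procesi,Donkin}. They are also generated in degree at most $(k+1)m^4$ \cite{DM-quiver}.

\begin{lemma}\label{lem:pullback}
If $A:V\to\Mat_m^k$ has degree at most one and has property (3) of Theorem~\ref{thm:main}, then $\bsep(G,V)\leq2m^3$.
\end{lemma}

\begin{proof}
By the forward implication in (3), matrix invariants pull back to $G$-invariants. Suppose that $\overline{O_v}$ and $\overline{O_w}$ are disjoint. By (3), some word $P$ has different characteristic polynomials at $A(v)$ and at $A(w)$.

Consider the unital subalgebra of $\Mat_m\times\Mat_m$ generated by the pairs $(A_i(v),A_i(w))$. It has dimension at most $2m^2$, so it is spanned by words of length less than $2m^2$. Hence some noncommutative polynomial $P'$ of degree less than $2m^2$ agrees with $P$ at both $A(v)$ and $A(w)$. The coefficients of the characteristic polynomial of $P'(A(u))$ are invariants of degree at most $2m^3$. One of them separates $v$ from $w$.
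\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Since $D\geq12$, Theorem~\ref{thm:main} and Lemma~\ref{lem:pullback} give
\[
\bsep(G,V)\leq2D^{\frac92\dim G}\leq D^{5\dim G}.
\]
For $p>0$, put $p^e=\dim\Sigma\leq D^{2\nu}\leq D^{\dim G}$. This equals $1$ if $p\geq D$. By Proposition~\ref{prop:word}, $f^{p^e}$ is the pullback of a matrix invariant. It is therefore a polynomial in $G$-invariants of degree at most
\[
(k+1)m^4\leq(N+2)m^6\leq D^{10\dim G}.\qedhere
\]
\end{proof}

\begin{remark}
Let $\widetilde G$ be a group acting on $V$ whose identity component $G$ has index $c$. Then $\bsep(\widetilde G,V)\leq cD^{5\dim G}$. Indeed, let $v$ and $w$ have disjoint $\widetilde G$-orbit closures. A general $G$-invariant $f$ of degree at most $D^{5\dim G}$ satisfies $f(gv)\neq f(w)$ for all $g\in\widetilde G$. The product of the $c$ translates of $f-f(w)$ vanishes at $w$ and not at $v$.
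\end{remark}

\section{Degree lower bounds for pairs of forms}\label{sec:lower}

Let $p>0$ and let $q\geq p$ be a power of $p$. In a basis $b_1,\dots,b_n$ of $W$, an element of $\mathcal Q_q$ has a unique expression $\sum c_{ij}b_i^qb_j$. The rank of the matrix $(c_{ij})$ does not depend on the basis.

Put $a=\lfloor(n-2)/3\rfloor$. Choose a basis of $W$ consisting of vectors
\[
x_1,\dots,x_a,\quad y_1,\dots,y_a,\quad s_1,\dots,s_a,\quad t,\quad z,
\]
and $n-3a-2$ further vectors $u_j$. Let $U$ be the span of the $x_i$, $y_i$ and $u_j$. Let $U'$ be the span of the $s_i$ and $t$. Then $W=U\oplus U'\oplus Kz$.

Let $\mathcal H$ be the additive group of $a\times a$ matrices $H$ with $H_{ij}^q=H_{ji}$. These are the Hermitian matrices over $\F_{q^2}$, so $\mathcal H$ has $q^{a^2}$ elements. Since $K$ is infinite, we can choose $\xi,\eta\in K^a$ with $\sum_{i,j}\xi_iH_{ij}\eta_j\neq0$ for every nonzero $H\in\mathcal H$. Define
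\[
F_1=\sum_{i=1}^a(x_i^qy_i-x_iy_i^q)+\sum_ju_j^{q+1},\qquad
F_2=\sum_{j=1}^as_j^qy_j-t^q\sum_{i=1}^a\xi_ix_i ,
\]
and
\[
w=(F_1+z^qt,\ F_2)\in\mathcal Q_q^{\oplus2}.
\]
The form $F_1$ has rank $\dim U$. The form $F_2$ has rank $a+1=\dim U'$, because $\xi\neq0$.

\subsection{Invariants of low degree}

\begin{lemma}\label{lem:vanish}
Let $V$ be as in Theorem~\ref{thm:lower}, and let $f\in K[V]^{\SL_n}$ be homogeneous with $0<\deg f<q^{a^2}$. Then $f(w)=0$.
\end{lemma}

\begin{proof}
For $H\in\mathcal H$, let $g_H\in\SL_n$ be given by
\[
x_i\longmapsto x_i+\sum_jH_{ij}y_j,\qquad s_j\longmapsto s_j+\Bigl(\sum_i\xi_iH_{ij}\Bigr)^{1/q}t,
\]
with all other basis vectors fixed. Then
\begin{align*}
g_HF_1-F_1&=\sum_{i,j}(H_{ij}^q-H_{ji})\,y_j^qy_i=0,\\
g_HF_2-F_2&=\sum_{i,j}\xi_iH_{ij}\,t^qy_j-t^q\sum_{i,j}\xi_iH_{ij}\,y_j=0 .
\end{align*}
Put $\tilde s=\sum_j\eta_j^{1/q}s_j$. Then $g_H\tilde s=\tilde s+\chi(H)t$, where $\chi(H)=(\sum_{i,j}\xi_iH_{ij}\eta_j)^{1/q}$. The map $\chi$ is additive, and it is injective by the choice of $\xi$ and $\eta$.

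Consider the polynomial
\[
\varphi(b,c)=f\bigl(F_1+z^q(b\tilde s+ct),\ F_2\bigr),\qquad b,c\in K .
\]
Invariance under $g_H$ gives $\varphi(b,b\chi(H))=\varphi(b,0)$. So for $b\neq0$, the polynomial $c\mapsto\varphi(b,c)-\varphi(b,0)$ has $q^{a^2}$ distinct roots and has degree less than $q^{a^2}$. Hence $\varphi(b,c)=\varphi(b,0)$ for all $b\neq0$, and so for all $b$. In particular,
\[
f(w)=\varphi(0,1)=\varphi(0,0)=f(F_1,F_2).
\]
The pair $(F_1,F_2)$ does not involve $z$. The one-parameter subgroup with weight $1-n$ on $z$ and weight $1$ on the other basis vectors drives it to $0$. So $f(F_1,F_2)=0$.
\end{proof}

\subsection{Semistability}
As in \cite{DM-poly}, we use a symmetry to restrict the flags that could destabilize the point.

\begin{lemma}\label{lem:semistable}
The point $w$ is not in the null cone.
\end{lemma}

\begin{proof}
Suppose that it is. By the Hilbert--Mumford criterion, there are a basis $b_1,\dots,b_n$ of $W$ and integer weights $\omega(b_1)\geq\dots\geq\omega(b_n)$ with sum $0$, such that every monomial in the two components of $w$ has positive weight.

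Fix these integers. The span of the monomials of positive weight is stable under the Borel subgroup of the flag $\langle b_1\rangle\subset\langle b_1,b_2\rangle\subset\cdots$. So the condition depends only on this flag, and it defines a nonempty closed subset of the flag variety.

Let $c\in K^*$ act on $U$, $U'$ and $Kz$ by the scalars $1$, $c^q$ and $c^{-1}$. This fixes $F_1+z^qt$ and rescales $F_2$, so it preserves the closed subset. By Borel's fixed point theorem the subset contains a fixed flag. We may therefore assume that each $b_i$ lies in $U$, lies in $U'$, or equals $z$. We may also assume that $t$ is one of the $b_i$. Indeed, replacing the last basis vector that occurs in $t$ by $t$ does not change the flag. Now $z^qt$ is a monomial, and it is different from the monomials of $F_1$. So $z^qt$ and all monomials of $F_1$ and $F_2$ have positive weight.

Let $\Lambda\geq0$ be the sum of the positive weights of the basis vectors in $U$. The coefficient matrix of $F_1$ on $U$ is invertible. A nonzero term of its determinant gives a permutation $b\mapsto b'$ of the basis of $U$ with $q\omega(b)+\omega(b')>0$ for all $b$. Hence the negative weights in $U$ sum to at least $-\Lambda/q$.

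Similarly, a nonzero maximal minor for $F_2$ gives an injection $b\mapsto b'$ from the basis of $U'$ to the basis of $U$ with $q\omega(b)+\omega(b')>0$. So the negative weights in $U'$ also sum to at least $-\Lambda/q$.

Finally, $q\omega(z)+\omega(t)>0$ gives $\omega(z)+\max(\omega(t),0)>0$. Adding these estimates, we obtain
\[
0=\sum_i\omega(b_i)>\Lambda-\frac{2\Lambda}{q}\geq0,
\]
which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
By Lemmas~\ref{lem:vanish} and~\ref{lem:semistable}, the homogeneous invariants of positive degree less than $q^{a^2}$ have a common zero outside the null cone.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:optimal}]
Here $N=2n^2$, $d=q+1$ and $h=n$. Since $q\geq n\geq5$, we have $D\leq15n^2q\leq q^5$ and $a\geq n/7$. Theorem~\ref{thm:lower} gives
\[
\bsep(G,V)\geq\sigma(G,V)\geq q^{n^2/49}\geq D^{(\dim G)/245}.
\]
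The statement about $m$ follows from Lemma~\ref{lem:pullback}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cubic}]
For pairs of cubic forms we have $D=O(n^3)$ and $\dim G=n^2-1$, so the upper bound follows from Theorem~\ref{thm:upper}. The lower bound is the case $q=2$ of Lemmas~\ref{lem:vanish} and~\ref{lem:semistable}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Artin} M.~Artin, \emph{On Azumaya algebras and finite dimensional representations of rings}, J. Algebra 11 (1969), 532--563.

\bibitem{BMS} M.~Blickle, M.~Musta\c{t}\u{a} and K.~E.~Smith, \emph{Discreteness and rationality of $F$-thresholds}, Michigan Math. J. 57 (2008), 43--61.

\bibitem{BL} P.~A.~Brooksbank and E.~M.~Luks, \emph{Testing isomorphism of modules}, J. Algebra 320 (2008), 4020--4029.

\bibitem{BFGOWW} P.~B\"urgisser, C.~Franks, A.~Garg, R.~Oliveira, M.~Walter and A.~Wigderson, \emph{Towards a theory of non-commutative optimization: geodesic first and second order methods for moment maps and polytopes}, arXiv:1910.12375.

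\bibitem{Cheng} R.~Cheng, \emph{$q$-bic forms}, preprint, 2023.

\bibitem{Derksen} H.~Derksen, \emph{Polynomial bounds for rings of invariants}, Proc. Amer. Math. Soc. 129 (2001), 955--963.

\bibitem{DK} H.~Derksen and G.~Kemper, \emph{Computational Invariant Theory}, 2nd ed., Springer, 2015.

\bibitem{DM-quiver} H.~Derksen and V.~Makam, \emph{Generating invariant rings of quivers in arbitrary characteristic}, J. Algebra 489 (2017), 435--445.

\bibitem{DM-weyl} H.~Derksen and V.~Makam, \emph{Weyl's polarization theorem in positive characteristic}, arXiv:1803.03602.

\bibitem{DM-oc} H.~Derksen and V.~Makam, \emph{Algorithms for orbit closure separation for invariants and semi-invariants of matrices}, Algebra Number Theory 14 (2020), 2791--2813.

\bibitem{DM-exp} H.~Derksen and V.~Makam, \emph{An exponential lower bound for the degrees of invariants of cubic forms and tensor actions}, Adv. Math. 368 (2020), 107136.

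\bibitem{DM-poly} H.~Derksen and V.~Makam, \emph{Polystability in positive characteristic and degree lower bounds for invariant rings}, arXiv:2107.06838.

\bibitem{Donkin} S.~Donkin, \emph{Invariants of several matrices}, Invent. Math. 110 (1992), 389--401.

\bibitem{EK} J.~Elmer and M.~Kohls, \emph{Zero-separating invariants for linear algebraic groups}, Proc. Edinb. Math. Soc. 59 (2016), 911--924.

\bibitem{FS} M.~A.~Forbes and A.~Shpilka, \emph{Explicit Noether normalization for simultaneous conjugation via polynomial identity testing}, APPROX--RANDOM 2013, 527--542.

\bibitem{GS} V.~S.~Grinberg and S.~V.~Sevast'yanov, \emph{Value of the Steinitz constant}, Funct. Anal. Appl. 14 (1980), 125--126.

\bibitem{Haboush} W.~J.~Haboush, \emph{Reductive groups are geometrically reductive}, Ann. of Math. 102 (1975), 67--83.

\bibitem{HT} N.~Hara and S.~Takagi, \emph{On a generalization of test ideals}, Nagoya Math. J. 175 (2004), 59--74.

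\bibitem{Heintz} J.~Heintz, \emph{Definability and fast quantifier elimination in algebraically closed fields}, Theoret. Comput. Sci. 24 (1983), 239--277.

\bibitem{Jantzen} J.~C.~Jantzen, \emph{Representations of Algebraic Groups}, 2nd ed., Amer. Math. Soc., 2003.

\bibitem{Kemper} G.~Kemper, \emph{Computing invariants of reductive groups in positive characteristic}, Transform. Groups 8 (2003), 159--176.

\bibitem{LO} J.~M.~Landsberg and G.~Ottaviani, \emph{Equations for secant varieties of Veronese and other varieties}, Ann. Mat. Pura Appl. 192 (2013), 569--606.

\bibitem{GCTV} K.~D.~Mulmuley, \emph{Geometric complexity theory V: Efficient algorithms for Noether normalization}, J. Amer. Math. Soc. 30 (2017), 225--309.

\bibitem{MFK} D.~Mumford, J.~Fogarty and F.~Kirwan, \emph{Geometric Invariant Theory}, 3rd ed., Springer, 1994.

\bibitem{Popov} V.~L.~Popov, \emph{Constructive invariant theory}, Ast\'erisque 87--88 (1981), 303--334.

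\bibitem{Procesi} C.~Procesi, \emph{The invariant theory of $n\times n$ matrices}, Adv. Math. 19 (1976), 306--381.

\bibitem{SVdB} \v{S}.~\v{S}penko and M.~Van den Bergh, \emph{Non-commutative resolutions of quotient singularities for reductive groups}, Invent. Math. 210 (2017), 3--67.

\end{thebibliography}

\end{document}
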